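\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Real hyperbolic groups with subgroups of prescribed finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed arithmetic real hyperbolic $d$-manifold of simplest type virtually maps onto $\Z^k$ with kernel of type $F_n$, for every $k$ and every $n\le d/2-C\sqrt d\log d$. For even $d$ one cannot reach $n=d/2$. We deduce a Bestvina--Brady theorem for hyperbolic groups, valid up to any given degree. In particular, for every $n$ there are cubulated hyperbolic groups with subgroups of type $F_n$ but not $FP_{n+1}$, and with subgroups of type $FP_n$ that are not finitely presented.
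\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic group is of type $F_n$ for all $n$, but its subgroups can fail to be. The first examples, finitely generated and not finitely presented, are due to Rips \cite{Rips}. Brady \cite{Brady} went one degree higher, and Lodha \cite{Lodha} found a second construction inside a product of three graphs. We call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{thm}[Brady, Lodha]\label{old}
Some cubulated hyperbolic group maps onto $\Z$ with a kernel that is finitely presented and not of type $FP_3$.
\end{thm}

Since then, subgroups of hyperbolic groups have been found that are of type $F_3$ but not $F_4$ \cite{LMP}, and of type $F$ but not hyperbolic \cite{IMM}. Kropholler \cite{Krop} found some of type $FP_2$ that are not finitely presented, and asked whether $FP_2$ can be replaced by $FP_n$. Finitely presented kernels of maps onto $\Z^k$ appear in \cite{KL}. The following theorem of \cite{LP} covers all degrees.

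\begin{thm}[Llosa Isenrich, Py]
For $n\ge1$, a cocompact arithmetic lattice of simplest type in $PU(n+1,1)$ virtually maps onto $\Z$ with kernel of type $F_n$ but not $FP_{n+1}(\Q)$.
\end{thm}

These complex hyperbolic lattices are not cubulated \cite{DP}. Real hyperbolic lattices of simplest type are, and by work of Kielak \cite{Kielak} and Fisher \cite{Fisher} they virtually map onto $\Z$ with kernel of type $FP_n(\Q)$ for $n<d/2$, where $d$ is the dimension. That method gives neither finite presentability nor type $FP_n$ over $\Z$. This obstacle is discussed by Italiano, Migliorini and Ng \cite{IMN}, who obtain finitely presented kernels for some hyperbolic right-angled Coxeter groups of every dimension $\ge3$. For real hyperbolic manifolds, the examples with finitely presented kernel that we know of have dimension at most $8$; see \cite{IMM,LMP,Guo}. Our first result applies in all large dimensions.

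\begin{thm}\label{A}
There is an absolute constant $C$ with the following property. Let $M$ be a closed arithmetic real hyperbolic manifold of simplest type and of dimension $d$. Let $k\ge1$ and
$$1\le n\le \frac d2-C\sqrt d\,\log d .$$
Then a finite index subgroup of $\pi_1(M)$ maps onto $\Z^k$ with kernel of type $F_n$.
\end{thm}

If $d$ is even, then $b^{(2)}_{d/2}(M)\neq0$, so no such kernel is of type $FP_{d/2}(\Q)$ \cite[Proposition 14]{LMP}. The leading term $d/2$ is therefore optimal.

Our second result controls finiteness properties exactly. It is the analogue, up to any chosen degree, of the theorem of Bestvina and Brady on right-angled Artin groups \cite{BB}.

\begin{thm}\label{B}
Let $L$ be a nonempty finite flag complex and let $n\ge2$. There is a torsion-free convex cocompact subgroup $G$ of a cocompact arithmetic real hyperbolic lattice, and an exact sequence
$$1\to H\to G\to\Z\to1,$$
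such that the following hold for all $1\le j\le n$ and all nonzero commutative rings $R$.
\begin{enumerate}
\item $G$ is hyperbolic, CAT$(-1)$, cubulated and virtually special.
\item $H$ is of type $F_j$ if and only if $L$ is $(j-1)$-connected.
\item $H$ is of type $FP_j(R)$ if and only if $\widetilde H_i(L;R)=0$ for all $i<j$.
\end{enumerate}
\end{thm}

Taking for $L$ a sphere, an acyclic complex that is not simply connected, or a Moore space gives the following.

\begin{cor}
For all $n\ge2$, all $1\le j<n$ and every prime $p$, each of the following occurs as the kernel of a map from a cubulated hyperbolic group onto $\Z$.
\begin{enumerate}
\item A group of type $F_n$ that is not of type $FP_{n+1}(R)$ for any nonzero $R$.
\item A group of type $FP_n$ that is not finitely presented.
\item A group of type $F_j$ and $FP_n(\Q)$ that is not of type $FP_{j+1}(\Z/p)$.
\end{enumerate}
\end{cor}

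Part (1) extends Theorem \ref{old} to all degrees, and part (2) answers Kropholler's question for every finite $n$.

As in \cite{LP}, we look for closed $1$-forms whose zeros have large index. In place of holomorphic forms we use theta series of Kudla--Millson type \cite{KM} with random coefficients. Random choices were used for algebraic fibering by Jankiewicz, Norin and Wise \cite{JNW}. The Hessian of our form at a point is almost a GOE matrix, so it is very unlikely to have much fewer than $d/2$ negative eigenvalues. We show that the exceptional points are sparse, by a multiscale count of the kind used in percolation theory, and we repair them by adding an exact form. This is done in Section 3. In Section 4 we prove Theorem \ref{B} by replacing the tori of the Salvetti complex with hyperbolic manifolds, in the spirit of the strict hyperbolization of Charney and Davis \cite{CD}.

\section{Preliminaries}

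Throughout, $C$ denotes an absolute constant that may change from line to line. Hyperbolic distance is written $\rho$. The eigenvalues of a symmetric bilinear form on a Euclidean space are $\lambda_1\le\lambda_2\le\cdots$, and $\|\cdot\|$ is the operator norm.

\subsection{Finiteness properties of groups}

A group is of type $F_n$ if it has a classifying space with finite $n$-skeleton. It is of type $FP_n(R)$ if the trivial module $R$ has a projective resolution over the group ring that is finitely generated up to degree $n$. We write $FP_n$ for $FP_n(\Z)$. Types $F_1$ and $FP_1$ both mean finitely generated. For $n\ge2$, type $F_n$ is equivalent to being finitely presented and of type $FP_n$.

A direct system of groups is \emph{essentially trivial} if each term maps trivially to some later term. We use \cite[Theorems 2.2 and 3.2]{Brown}. The first of these is stated there over $\Z$, and its proof is the same over $R$.

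\begin{thm}[Brown]\label{brown}
Let $n\ge2$. Let $H$ act on a contractible complex $\Delta$ with cell stabilizers of type $F_n$, and let $\Delta$ be an increasing union of $H$-cocompact subcomplexes $\Delta_r$. For $j\le n$, the group $H$ is of type $FP_j(R)$ if and only if the system $\widetilde H_i(\Delta_r;R)$ is essentially trivial for all $i<j$. If $H$ is finitely generated, it is finitely presented if and only if the system $\pi_1(\Delta_r)$ is essentially trivial.
\end{thm}

\subsection{Morse theory for closed $1$-forms}

Let $M$ be a closed aspherical Riemannian manifold with fundamental group $\Gamma$. A nonzero class in $H^1(M;\R)$ is represented by a closed form, which has a primitive $f$ on the universal cover. The invariant $\Sigma^n(\Gamma)$ consists of the nonzero classes for which the superlevel sets of $f$ are essentially $(n-1)$-connected; see \cite[Section 2.1]{LP}. The next result is from \cite{Renz}.

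\begin{thm}[Renz]\label{renz}
The set $\Sigma^n(\Gamma)$ is open. A subgroup containing $[\Gamma,\Gamma]$ is of type $F_n$ if and only if every nonzero class that vanishes on it lies in $\Sigma^n(\Gamma)$.
\end{thm}

For a closed $1$-form $\theta$, the covariant derivative $\nabla\theta$ is symmetric. It is the Hessian of a local primitive.

\begin{lemma}\label{morse}
If $\lambda_{n+1}(\nabla\theta)<0$ everywhere on $M$, then $[\theta]\ne0$ and $-[\theta]\in\Sigma^n(\Gamma)$.
\end{lemma}

\begin{proof}
A primitive of $\theta$ on $M$ would have a minimum, so $[\theta]\neq0$. After adding a $C^1$-small exact form, the zeros of $\theta$ are nondegenerate and have index at least $n+1$. Consider the downward gradient flow of a primitive $f$ on the universal cover. The points that flow to a critical point form a countable union of submanifolds of codimension at least $n+1$. Along every other trajectory $f$ tends to $-\infty$.

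A sphere of dimension less than $n$ in $\{f<0\}$ bounds a disc in the universal cover. After a small perturbation the disc misses these submanifolds. By compactness the flow then carries it into $\{f<0\}$, and its boundary stays in $\{f<0\}$ throughout. So $\{f<0\}$ is $(n-1)$-connected.
\end{proof}

\subsection{Arithmetic lattices}

Let $X=\mathbb H^d$ be the upper sheet of the hyperboloid in $\R^{d,1}$, and let $g$ be its metric.

\begin{defn}
A \emph{datum} of dimension $d$ consists of a Euclidean space $E$, a lattice $\Lambda$ in $V=\R^{d,1}\oplus E$, and a group $\Gamma_0<O^+(d,1)\times O(E)$ that preserves $\Lambda$ and acts cocompactly on $X$. We put $D=\dim V$. For an integer $t\ge 2$, $\Gamma_t$ is the kernel of the action of $\Gamma_0$ on $\Lambda/t^2\Lambda$.
\end{defn}

Since $\Gamma_0$ is discrete, it acts properly on $X$. Also $[\Gamma_0:\Gamma_t]\le t^{2D^2}$.

Let $F\neq\Q$ be a totally real number field. Let $q$ be a quadratic form on $F^{d+1}$ that has signature $(d,1)$ at one real place and is positive definite at the others. Then $V=F^{d+1}\otimes_\Q\R$, $\Lambda=\mathcal O_F^{d+1}$ and $\Gamma_0=O^+(q,\mathcal O_F)$ form a datum. For $d\ge4$, the closed arithmetic manifolds \emph{of simplest type} are those whose fundamental groups are commensurable with such a $\Gamma_0$.

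Data can be restricted. Suppose that the stabilizer in $\Gamma_0$ of a totally geodesic subspace $X'\subset X$ acts cocompactly on $X'$. Moving the orthogonal complement of the span of $X'$ into $E$ gives a datum of dimension $\dim X'$, with the same $V$ and $\Lambda$.

For $\nu=(\nu_0,\nu_1)\in V$ let $s=s_\nu$ be the function $x\mapsto\langle x,\nu_0\rangle$ on $X$. Its gradient is $v=\nu_0+sx$, and $\nabla\dd s=sg$. Each $x\in X$ defines a Euclidean norm on $V$ by
$$|\nu|_x^2=s^2+|v|^2+|\nu_1|^2=\langle\nu_0,\nu_0\rangle+2s^2+|\nu_1|^2 .$$
If $r=\rho(x,y)$, then the eigenvalues of $|\cdot|_y^2$ relative to $|\cdot|_x^2$ are $e^{2r},e^{-2r},1,\dots,1$. By cocompactness there is $c>0$ such that, for every $x$, nonzero vectors of $\Lambda$ have norm at least $c$, and $\Lambda$ has a basis of vectors of norm at most $1/c$.

\begin{lemma}\label{inj}
For large $t$, each nontrivial $\gamma\in\Gamma_t$ moves every point of $X$ by more than $\log t$.
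\end{lemma}

\begin{proof}
Given $x$, choose a vector $\nu$ of such a basis with $\gamma\nu\ne\nu$. Then $ct^2\le|\gamma\nu-\nu|_x\le(e^{\rho(x,\gamma x)}+1)/c$.
\end{proof}

\subsection{Gaussian estimates}

We use two standard facts about a continuous centered Gaussian process $(Y_a)$ on a compact set \cite[Theorems 1.3.3 and 2.1.1]{AT}.
\begin{itemize}
\item (Dudley) $\Ex\sup Y_a\le C\int_0^\infty\sqrt{\log\mathsf N(\varepsilon)}\,\dd\varepsilon$, where $\mathsf N(\varepsilon)$ is the covering number for the $L^2$ metric.
\item (Borell--TIS) If all variances are at most $\sigma^2$, then $\sup Y_a$ exceeds its mean by $u$ with probability at most $e^{-u^2/2\sigma^2}$.
\end{itemize}

A \emph{GOE matrix} is a centered Gaussian symmetric $d\times d$ matrix $A$ such that $\Ex\operatorname{tr}(AB)\operatorname{tr}(AB')=2\operatorname{tr}(BB')$ for all symmetric $B,B'$. The next proof is the logarithmic energy argument of Ben Arous and Guionnet \cite{BG}, with the error terms retained.

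\begin{lemma}\label{goe}
There is an absolute constant $C_0$ such that, if $d$ is large and $n(d)=\lfloor d/2-C_0\sqrt d\log d\rfloor$, then a GOE matrix satisfies
$$\Pb\big(\lambda_{n(d)+3}>-2\big)\le e^{-1000\,d\log d}.$$
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_d$ be the eigenvalues divided by $\sqrt d$, in random order, and let $\mu$ be their empirical measure. Let $\mu_0$ be the semicircle law on $[-2,2]$. We recall the following from \cite[Sections 2.5 and 2.6]{AGZ}. The joint density is
$$Z^{-1}\exp\Big(\sum_{i<j}\log|x_i-x_j|-\frac d4\sum_i x_i^2\Big),$$
and Mehta's integral gives $\log Z=-3d^2/8+O(d\log d)$. The potential $U(x)=\int\log|x-y|\,\dd\mu_0(y)$ is at most $x^2/4-1/2$, with equality on $[-2,2]$, and $\int U\dd\mu_0=-1/4$.

Put $\varepsilon=1/d$ and
$$\ell(x)=\tfrac12\log(x^2+\varepsilon^2)=\log\varepsilon+\int_0^\infty e^{-\varepsilon\xi}(1-\cos x\xi)\frac{\dd\xi}\xi .$$
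Define $\delta\ge0$ by
$$\delta^2=\int_0^\infty e^{-\varepsilon\xi}|\hat\mu(\xi)-\hat\mu_0(\xi)|^2\frac{\dd\xi}{\xi}=-\iint\ell(x-y)\,\dd(\mu-\mu_0)\,\dd(\mu-\mu_0).$$
Since $\ell\ge\log|\cdot|$ and $\ell*\mu_0\le U+\varepsilon$, we have
\begin{align*}
\sum_{i<j}\log|x_i-x_j|&\le\frac{d^2}2\iint\ell(x-y)\,\dd\mu\,\dd\mu+\frac d2\log d\\
&\le-\frac{d^2\delta^2}2+d\sum_iU(x_i)+\frac{d^2}8+Cd\log d .
\end{align*}
So the density is at most $e^{-d^2\delta^2/2+Cd\log d}\prod_i e^{-d(x_i^2/4-1/2-U(x_i))}$. Each factor of the product has integral at most $C$. Hence $\delta\le C\sqrt{(\log d)/d}$ outside an event of probability $e^{-1000\,d\log d}$.

Let $h$ be the convolution of the indicator function of $[-3,-3/\sqrt d]$ with the Cauchy density of scale $\varepsilon$. Then $|\hat h(\xi)|\le\min(3,2/|\xi|)e^{-\varepsilon|\xi|}$. By Cauchy--Schwarz, $|\int h\,\dd(\mu-\mu_0)|\le C\delta\sqrt{\log d}$. We have $0\le h\le1$, with $h\le d^{-1/2}$ on $[-2/\sqrt d,\infty)$ and $h\ge1-d^{-1/2}$ on $[-2,-4/\sqrt d]$. Therefore the number of eigenvalues below $-2$ is at least
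$$d\int h\,\dd\mu-\sqrt d\ \ge\ \frac d2-C\sqrt d-Cd\,\delta\sqrt{\log d}.$$
The lemma follows.
\end{proof}

\section{A real hyperbolic example}

In this section we fix a datum whose dimension $d$ exceeds a suitable absolute constant, and we put $n=n(d)$. The integer $t$ is large in terms of the datum. Constants in $O(\cdot)$ may depend on the datum.

Normalize Lebesgue measure on $V$ by $\int e^{-|\nu|_x^2/2}\dd\nu=1$; this does not depend on $x$. Let $\kappa$ be the covolume of $\Lambda$. For $\nu\in V$ put
$$\alpha_\nu=e^{-|\nu|_x^2/4}\,\dd s_\nu .$$
This $1$-form on $X$ is a constant multiple of $e^{-s^2/2}\dd s$. So it is closed, and
\begin{equation}\label{hess}
\nabla\alpha_\nu=e^{-|\nu|_x^2/4}\,s\,(g-\dd s\otimes\dd s).
\end{equation}

\begin{defn}
Let $w_{[\nu]}$, for $[\nu]\in\Lambda/t^2\Lambda$, be independent standard Gaussian variables. The \emph{theta series} of the datum is
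$$\omega=(\kappa t^{-D})^{1/2}\sum_{\nu\in\Lambda}w_{[\nu]}\,\alpha_{\nu/t}.$$
\end{defn}

The series converges locally uniformly with all its derivatives. The form $\omega$ is closed and $\Gamma_t$-invariant, and its law is $\Gamma_0$-invariant. Its restriction to a subspace $X'$ as in Section 2.3 is the theta series of the restricted datum. We shall prove the following.

\begin{prop}\label{main}
There is $c_1>0$, depending on the datum, such that for large $t$ the following holds with probability at least $1-e^{-c_1(\log t)^2}$. There is a smooth $\Gamma_t$-invariant function $\Psi$ on $X$ with
$$\lambda_{n+1}(\nabla\omega+\nabla\dd\Psi)\le-\tfrac12\quad\text{everywhere.}$$
\end{prop}

\subsection{Covariances}

A \emph{component of order $j$ at $x$} is a random variable $(\nabla^j\omega)_x(u_0,\dots,u_j)$, where $1\le j\le3$ and the $u_i$ are unit tangent vectors.

\begin{lemma}\label{cov}
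Let $Y,Y'$ be components at $x,y$, where $r=\rho(x,y)\le\frac12\log t$. Then
$$|\Ex YY'|\le Cd^7e^{-r}+O(t^{-1/2}).$$
Moreover, in an orthonormal frame, the covariance of $(\nabla\omega)_x$ is within $O(t^{-1/2})$ of the covariance of a GOE matrix.
\end{lemma}

\begin{proof}
Let $\Phi(\nu),\Phi'(\nu)$ be the corresponding components of $\alpha_\nu$. Differentiating (\ref{hess}) with $\nabla\dd s=sg$ shows that $\Phi$ is $e^{-|\nu|_x^2/4}$ times a polynomial in $s$, the $\dd s(u_i)$ and the $g(u_i,u_l)$. This polynomial has universal coefficients and degree at most $7$ in $\nu_0$. In particular
$$|\Phi(\nu)|\le C(1+|\nu_0|_x)^7e^{-|\nu|_x^2/4},$$
and $\Phi$ and its gradient in $\nu$ are $O(e^{-|\nu|_x^2/5})$. The same holds for $\Phi'$ and $y$. We have
$$\Ex YY'=\kappa t^{-D}\sum_{\nu\equiv\nu'\ (t^2\Lambda)}\Phi(\nu/t)\Phi'(\nu'/t).$$

The norms at $x$ and $y$ differ by a factor of at most $\sqrt t$. If $\nu\ne\nu'$ are congruent, then $|\nu/t-\nu'/t|_x\ge ct$. So one of $|\nu/t|_x$ and $|\nu'/t|_y$ is at least $c\sqrt t/2$, and the sum of these terms is exponentially small in $t$. The terms with $\nu=\nu'$ form a Riemann sum of mesh $O(1/t)$ for a function whose gradient is $O(\sqrt t\,e^{-|\nu|_x^2/5})$. Thus
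$$\Ex YY'=\int\Phi\Phi'\,\dd\nu+O(t^{-1/2}).$$

Let $Q=(|\cdot|_x^2+|\cdot|_y^2)/2$. Its determinant relative to $|\cdot|_x^2$ is $\cosh^2r$, so $e^{-Q/2}\dd\nu$ has mass $1/\cosh r$. For the normalized measure, $Q(\nu_0)$ is chi-squared with $d+1$ degrees of freedom. Since $|\nu_0|_x^2$ and $|\nu_0|_y^2$ are at most $2Q(\nu_0)$, we get $\int|\Phi\Phi'|\dd\nu\le Cd^7e^{-r}$.

Finally let $x=y$. For the measure $e^{-|\nu|_x^2/2}\dd\nu$, the variables $s$ and $v$ are independent standard Gaussians. By (\ref{hess}), the limiting covariance of $\nabla\omega$ against symmetric matrices $B,B'$ is
$$\Ex\,s^2\big(\operatorname{tr}B-B(v,v)\big)\big(\operatorname{tr}B'-B'(v,v)\big)=2\operatorname{tr}(BB').\qedhere$$
\end{proof}

Let $W(x)$ be the supremum of the absolute values of all components of order $1$ or $2$ at points of the ball $B(x,1)$. Call $x_1,\dots,x_p\in X$ \emph{spread} if $p\le(\log t)^2$, all their mutual distances are at most $\frac14\log t$, and
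$$\sum_{l\ne i}e^{-\rho(x_i,x_l)}\le d^{-13}\quad\text{for each }i.$$
Subsets of a spread set are spread.

\begin{lemma}\label{multi}
If $x_1,\dots,x_p$ are spread, then:
\begin{enumerate}
\item $\Pb\big(\sum_iW(x_i)^2\ge d^{12}m\big)\le e^{-d^3m}$ for every $m\ge p$.
\item $\Pb\big(\lambda_{n+3}((\nabla\omega)_{x_i})>-2\text{ for all }i\big)\le e^{-999\,p\,d\log d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Trivialize the tangent bundle of $B(x,1)$ by radial parallel transport. The connection form then has norm at most $C$. Components of order $j\le2$ are indexed by $B(x,1)\times(S^{d-1})^{j+1}$, which is covered by $(C/\varepsilon)^{4d}$ balls of radius $\varepsilon\le1$. By Lemma \ref{cov}, components of order at most $3$ have $L^2$ norm at most $Cd^{7/2}$. So those of order $j\le 2$ are $Cd^{7/2}$-Lipschitz functions of the index, with values in $L^2$. Dudley's bound gives $\Ex W(x)\le Cd^4$, and Borell--TIS then gives $\Ex W(x)^2\le d^{10}$.

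The variable $S=(\sum W(x_i)^2)^{1/2}$ is the supremum of $\sum a_iY_i$, where $\sum a_i^2=1$ and $Y_i$ is a component of order at most $2$ at a point of $B(x_i,1)$. By Lemma \ref{cov}, the covariance matrix of the $Y_i$ has absolute row sums at most $Cd^7+O(pt^{-1/2})\le d^8$. So $\sum a_iY_i$ has variance at most $d^8$. Since $\Ex S\le d^5\sqrt m$, Borell--TIS bounds $\Pb(S\ge d^6\sqrt m)$ by $\exp(-(d^6-d^5)^2m/2d^8)\le e^{-d^3m}$.

(2) Give symmetric matrices the Hilbert--Schmidt norm, and let $\Sigma$ be the covariance operator of the tuple $((\nabla\omega)_{x_i}/\sqrt2)_i$. By Lemma \ref{cov}, its diagonal blocks are $I+O(t^{-1/2})$. Its $(i,l)$ block has norm at most $Cd^9e^{-\rho(x_i,x_l)}+O(t^{-1/2})$. Summing along rows gives $\|\Sigma-I\|\le d^{-3}$. Hence the density of the tuple is at most
$$\Big(\frac{1+d^{-3}}{1-d^{-3}}\Big)^{pd^2/2}\le2^p$$
times the centered Gaussian density with covariance $(1+d^{-3})I$. For the latter density the $(\nabla\omega)_{x_i}$ are independent GOE matrices multiplied by $\sqrt{1+d^{-3}}$. Now apply Lemma \ref{goe}.
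\end{proof}

\subsection{The exceptional points are sparse}

Put
$$N=d^4,\qquad r_j=100\,d^{2j}\log d\quad(j\ge0),$$
and let $J$ be the largest index with $r_J\le\log t$. Since $N^J=(r_J/r_0)^2$,
\begin{equation}\label{top}
(\log t)^2/r_1^2\le N^J\le(\log t)^2 .
\end{equation}

\begin{defn}
Let $Z_0$ be the set where $\lambda_{n+3}(\nabla\omega)>-1$. For $j\ge0$, let $Z_{j+1}$ be the set of points $x$ that satisfy at least one of the following.
\begin{enumerate}
\item $\|(\nabla\omega)_x\|\ge d^6N^{(j+1)/2}$.
\item The closed ball $B(x,r_j+1)$ contains $N$ points of $Z_j$ at mutual distances at least $r_j/2$.
\end{enumerate}
\end{defn}

These sets are $\Gamma_t$-invariant. Put $\eta=d^{-6}$. Comparing volumes shows that an $\eta$-separated set has at most $(d^6e^{r+1})^d$ points in a ball of radius $r$. In particular
\begin{equation}\label{pack}
\text{it has at most }\tfrac12e^{2dr_j}\text{ points in a ball of radius }r_j+2 .
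\end{equation}

\begin{lemma}\label{sparse}
For some $c_1>0$ and all large $t$, we have $\Pb(Z_J\neq\emptyset)\le e^{-c_1(\log t)^2}$.
\end{lemma}

\begin{proof}
Fix a maximal $\eta$-separated set $\mathcal N\subset X$. A \emph{$j$-tree at $x\in\mathcal N$} is one of the following objects, each of which comes with an event.
\begin{itemize}
\item A \emph{large leaf} at $x$, of weight $N^j$. It occurs if $W(x)^2\ge d^{12}N^j$.
\item For $j=0$, a \emph{deficient leaf} at $x$, of weight $1$. It occurs if $\lambda_{n+3}((\nabla\omega)_x)>-2$.
\item For $j\ge1$, a list of $N$ trees of level $j-1$, at points of $\mathcal N\cap B(x,r_{j-1}+2)$ whose mutual distances are at least $r_{j-1}/2-1$. It occurs if all $N$ of them occur.
\end{itemize}
The leaves of a $j$-tree have total weight $N^j$.

{\bf Step 1}: \emph{If $z\in Z_j$, $x\in\mathcal N$ and $\rho(x,z)\le\eta$, then some $j$-tree at $x$ occurs.}
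Let $j=0$, and suppose that the large leaf does not occur. Then $W(x)<d^6$, so the eigenvalues of $\nabla\omega$ at $x$ and at $z$ differ by at most $\eta W(x)<1$. Hence the deficient leaf occurs. For $j\ge1$, condition (1) gives a large leaf. Under condition (2), move the $N$ points by at most $\eta$ into $\mathcal N$ and use induction.

{\bf Step 2}: \emph{There are at most $\exp(300N^Jd\log d)$ trees of level $J$ at $x$.}
The root is of one of two kinds. There are at most $N^{J-j}$ nodes of level $j<J$. Given its parent, each has at most $e^{2dr_j}$ choices of position and kind, by (\ref{pack}). Finally,
$$\sum_{j<J}2dr_jN^{J-j}\le200N^Jd\log d\sum_{j\ge0}d^{-2j}.$$

{\bf Step 3}: \emph{A given $J$-tree occurs with probability at most $\exp(-400N^Jd\log d)$.}
The descendants of a node of level $j$ lie within $\sum_{i<j}(r_i+2)\le r_j/10$ of it. So any two leaves are within $r_J/5$ of each other. Two leaves whose lowest common ancestor has level $j+1$ are at least $r_j/2-1-r_j/5\ge r_j/4$ apart. For a given leaf there are at most $N^{j+1}$ such partners, and
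$$\sum_{j\ge0}N^{j+1}e^{-r_j/4}\le\sum_{j\ge0}d^{-21(j+1)}\le d^{-13}.$$
Together with (\ref{top}), this shows that the leaves are spread. If the large leaves have total weight $m\ge N^J/2$, apply Lemma \ref{multi}(1) to them. Otherwise there are at least $N^J/2$ deficient leaves, and we apply Lemma \ref{multi}(2) to those.

To conclude, note that $[\Gamma_0:\Gamma_t]$ translates of a fixed compact set meet every $\Gamma_t$-orbit. So there is a fixed set of $t^{O(1)}$ points of $\mathcal N$ that comes within $\eta$ of every orbit. By the three steps,
$$\Pb(Z_J\ne\emptyset)\le t^{O(1)}\exp(-100N^Jd\log d),$$
and (\ref{top}) finishes the proof.
\end{proof}

\subsection{Correcting the form}

For $y\in X$ let $c_y=\cosh\rho(\cdot,y)$. Then $\nabla\dd c_y=c_yg$ and $|\dd c_y|\le c_y$. Hence
\begin{equation}\label{bump}
\nabla\dd(1/c_y)=\frac1{c_y}\,(-g+2\vartheta_y\otimes\vartheta_y),\qquad\vartheta_y=\frac{\dd c_y}{c_y},\quad|\vartheta_y|\le1 .
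\end{equation}
The point of this formula is that any positive combination of the functions $1/c_y$ has Hessian negative definite on a subspace of codimension two, however many terms it has.

\begin{proof}[Proof of Proposition \ref{main}]
By Lemma \ref{sparse} we may assume that $Z_J=\emptyset$. For $j<J$, let $Y_j$ be maximal among the $\Gamma_t$-invariant subsets of $Z_j$ whose points are at mutual distances at least $r_j/2$. By Lemma \ref{inj}, every point of $Z_j$ lies within $r_j/2$ of $Y_j$.

Fix a smooth function $\beta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $U_j=\cosh r_j$. The function $\psi_{j,y}=\beta(c_y/U_j)/c_y$ is supported in $B(y,r_j+1)$. Where $c_y\le U_j$, its Hessian is given by (\ref{bump}). Elsewhere its Hessian has norm at most $C_1/U_j$, for an absolute constant $C_1$. Define
$$\Psi=\sum_{j<J}A_j\sum_{y\in Y_j}\psi_{j,y},\qquad A_j=\frac{U_j}{2^{j+2}C_1N}.$$
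This sum is locally finite and $\Gamma_t$-invariant.

Fix $x\in X$. Let $m_j$ be the number of points of $Y_j$ in $B(x,r_j+1)$. Then $m_j\le e^{2dr_j}$ by (\ref{pack}), and $m_j<N$ unless $x\in Z_{j+1}$. Put
$$S=\sum_{j<J}\ \sum_{y\in Y_j,\ c_y(x)\le U_j}\frac{A_j}{c_y(x)},\qquad\mathcal E=\sum_{j<J}2^{-j-2}\frac{m_j}N .$$
By (\ref{bump}), at $x$ we have $\nabla\dd\Psi\le S(-g+2T)+\mathcal Eg$, where $T$ is positive semidefinite and has trace at most $1$. At most two eigenvalues of $T$ exceed $1/3$. So there is a subspace of $T_xX$, of codimension two, on which
\begin{equation}\label{codim}
\nabla\dd\Psi\le(\mathcal E-S/3)\,g .
\end{equation}

{\bf Case 1}: \emph{$x$ lies in no $Z_j$.} Then $\mathcal E\le1/2$, and $\nabla\omega\le-g$ on a subspace of dimension $n+3$. Intersecting this with the subspace in (\ref{codim}) gives the required inequality.

{\bf Case 2}: \emph{$x$ lies in some $Z_j$.} Take the largest such $j\le J$. Then $j<J$, and $m_i<N$ for $i\ge j$. For $i<j$ we have $m_i\le e^{2r_j/d}$. So $\mathcal E\le e^{r_j/10}$. Since $x\notin Z_{j+1}$, also $\|(\nabla\omega)_x\|\le d^{2j+8}\le e^{r_j/10}$. On the other hand, $x$ is within $r_j/2$ of $Y_j$, so
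$$S\ge\frac{A_j}{\cosh(r_j/2)}\ge\frac{e^{r_j/2}}{2^{j+3}C_1N}\ge e^{r_j/3}.$$
Thus $\nabla\omega+\nabla\dd\Psi\le-g$ on the subspace in (\ref{codim}), whose dimension is $d-2\ge n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By enlarging $C$ we may assume that $d$ is large, and it suffices to treat $n=n(d)$. It also suffices to treat one group $\Gamma_t$ for a datum with $\Gamma_0$ commensurable with $\pi_1(M)$, since the conclusion passes to finite index subgroups. By Lemma \ref{inj}, $\Gamma_t\backslash X$ is a closed manifold.

Take independent copies $\omega_1,\dots,\omega_k$ of $\omega$. For a unit vector $a\in\R^k$, the form $\omega_a=\sum a_i\omega_i$ has the law of $\omega$. With probability tending to $1$, all the Gaussian coefficients are at most $t$ in absolute value, and then $\|\nabla\omega_i\|=O(t^{D/2+1})$ everywhere. Choose a $t^{-D-2}$-dense subset of $S^{k-1}$ with $t^{O(1)}$ elements. With probability tending to $1$, the conclusion of Proposition \ref{main} holds for $\omega_a$ at all these elements. In that case, for every $a\in S^{k-1}$ there is an invariant function $\Psi$ with $\lambda_{n+1}(\nabla\omega_a+\nabla\dd\Psi)<0$ everywhere.

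By Lemma \ref{morse}, the classes $[\omega_i]$ span a $k$-dimensional subspace of $H^1(\Gamma_t;\R)$ whose nonzero elements all lie in $\Sigma^n(\Gamma_t)$. Since $\Sigma^n$ is open and $S^{k-1}$ is compact, a nearby rational subspace has the same property. It defines a map of $\Gamma_t$ onto $\Z^k$, and the kernel is of type $F_n$ by Theorem \ref{renz}.
\end{proof}

\section{A subgroup with the finiteness properties of a flag complex}

Let $L$ and $n$ be as in Theorem \ref{B}. Let $\{1,\dots,m\}$ be the vertex set of $L$, and count $\emptyset$ as a simplex of $L$. Choose $b\ge3$ so that, for all $d\ge b$, Proposition \ref{main} applies and $n(d)\ge n$. We use the datum of dimension $mb$ given by the form
$$-\sqrt2\,x_0^2+x_1^2+\dots+x_{mb}^2\quad\text{over }F=\Q(\sqrt2).$$
Divide $x_1,\dots,x_{mb}$ into $m$ blocks of size $b$. Let $\tau_i\in\Gamma_0$ change the signs of the $i$th block. For $\sigma\subset\{1,\dots,m\}$, let $X_\sigma\cong\mathbb H^{b|\sigma|}$ be the common fixed set of the $\tau_i$ with $i\notin\sigma$. The subspace $X_\emptyset$ is a point $o$.

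Fix $R_0$ so large that $R_0$-local $(1,\log8)$-quasigeodesics in $X$ are global quasigeodesics with uniform constants \cite[Chapter 3]{CDP}. As before, $t$ is large.

\begin{defn}
A \emph{mirror of type $i$} is the fixed set of an involution in the coset $\Gamma_t\tau_i$. A \emph{flat of type $\sigma$} is a nonempty intersection of mirrors, one of type $i$ for each $i\notin\sigma$. Let $P$ be the union of the flats whose types are simplices of $L$. Let $K$ be the component of $P$ containing $o$, and let $G$ be the stabilizer of $K$ in $\Gamma_t$.
\end{defn}

The group $\Gamma_t$ permutes the mirrors of each type, because it is normal in $\Gamma_0$.

\begin{lemma}\label{local}
A ball of radius $R_0$ meets at most one mirror of each type. If $I$ is the set of types that it meets, then some isometry of $X$ carries these mirrors to the fixed sets of the $\tau_i$, $i\in I$.
\end{lemma}

\begin{proof}
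Let $a,a'$ be involutions whose mirrors meet the ball. Their commutator lies in $\Gamma_t$, and so does $aa'$ if they have the same type. These elements move the center by at most $8R_0$, so they are trivial by Lemma \ref{inj}. We thus have commuting involutions $a_i\in\Gamma_t\tau_i$, one for each $i\in I$.

The $a_i$ and the $\tau_i$ define two representations of $(\Z/2)^I$ on $F^{mb+1}$. Their characters take integer values of absolute value at most $mb+1$, and are congruent modulo $t^2$. So the characters are equal. The $a_i$ have a common fixed point, which we move to $o$ by an isometry. We then have two orthogonal representations on $T_oX$ with the same character, and these are conjugate in $O(mb)$.
\end{proof}

Consequently the flats form a locally finite family, and a flat of type $\sigma$ is a copy of $\mathbb H^{b|\sigma|}$. Two flats of types $\sigma,\sigma'$ are disjoint or meet in a flat of type $\sigma\cap\sigma'$. If $\sigma\subset\sigma'$, a flat of type $\sigma$ lies in exactly one flat of type $\sigma'$. By local finiteness, $G$ acts cocompactly on $K$, and the stabilizer $\Gamma_A$ in $\Gamma_t$ of a flat $A$ acts cocompactly on $A$. If $A\subset K$, then $\Gamma_A\subset G$.

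\begin{lemma}\label{cat}
With its path metric, $K$ is CAT$(-1)$ and is quasi-isometrically embedded in $X$. The group $G$ is convex cocompact and satisfies Theorem \ref{B}(1).
\end{lemma}

\begin{proof}
By Lemma \ref{local}, inside a ball of radius $R_0$ the set $P$ agrees, up to isometry, with
$$P_I=\bigcup\{X_\sigma:\ \sigma\in L,\ \sigma\supset I^c\}.$$
If $P_I$ is nonempty, it is the hyperbolic cone on an all-right spherical complex. The simplices of this complex are the sets of signed coordinate vectors, no two of them opposite, whose blocks together with $I^c$ form a simplex of $L$. This complex is flag because $L$ is. So $P_I$ is CAT$(-1)$ by the theorems of Gromov and Berestovskii \cite[II.5.18, II.3.14]{BH}. Hence the universal cover $\widetilde K$ is CAT$(-1)$.

Let $y\in X_\sigma$ and $z\in X_{\sigma'}$ be points of $P_I$, where $\sigma$ and $\sigma'$ are as in the union above. Let $y',z'$ be their projections to $X_{\sigma\cap\sigma'}$. Distinct blocks are orthogonal, so
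$$\cosh\rho(y,z)=\cosh\rho(y,y')\,\cosh\rho(y',z')\,\cosh\rho(z',z).$$
The path $y,y',z',z$ lies in $P_I$ and therefore has length at most $\rho(y,z)+\log8$.

A geodesic of $\widetilde K$ of length less than $R_0$ projects to a local geodesic in some $P_I$, and this is a geodesic of $P_I$. So geodesics of $\widetilde K$ map to $R_0$-local $(1,\log8)$-quasigeodesics of $X$. By the choice of $R_0$, the map $\widetilde K\to X$ is a quasi-isometric embedding. The deck group of $\widetilde K\to K$ then has bounded orbits. It thus fixes a point, and so it is trivial.

Hence $G$ is a CAT$(-1)$ group and is quasiconvex in $\Gamma_t$. The lattice $\Gamma_t$ is cubulated \cite{BW}. A quasiconvex subgroup of a cubulated hyperbolic group is cubulated \cite{Haglund,SW}, and a cubulated hyperbolic group is virtually special \cite{Agol}.
\end{proof}

\begin{lemma}\label{char}
For large $t$ there is a homomorphism $\phi:\Gamma_t\to\Z$ such that, for every flat $A$ of nonempty type, $\phi|_{\Gamma_A}$ is nonzero and has kernel of type $F_n$.
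\end{lemma}

\begin{proof}
Flats are fixed sets of finite subgroups of $\Gamma_0$, and these subgroups fall into finitely many conjugacy classes. So the flats are $\Gamma_0$-translates of the members of a finite list of subspaces that does not depend on $t$. They form $t^{O(1)}$ orbits under $\Gamma_t$.

For each flat $A$ of nonempty type, apply Proposition \ref{main} to $\omega|_A$ and to $-\omega|_A$, using the restricted datum. Since the law of $\omega$ is $\Gamma_0$-invariant, one constant $c_1$ serves for all $A$. A union bound over the orbits and Lemma \ref{morse} give a class $\xi\in H^1(\Gamma_t;\R)$ with $\pm\xi|_{\Gamma_A}\in\Sigma^n(\Gamma_A)$ for all such $A$. These are finitely many open conditions, so we may take $\xi$ rational. Let $\phi$ be a nonzero integral multiple of $\xi$, and apply Theorem \ref{renz}.
\end{proof}

Since $L$ is nonempty, $K$ contains a flat of nonempty type. So $\phi(G)\cong\Z$. Let $H$ be the kernel of $\phi|_G$.

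\begin{proof}[Proof of Theorem \ref{B}]
It remains to prove (2) and (3). Let $\Delta$ be the order complex of the poset of flats in $K$ with type in $L$. These flats form a locally finite cover of $K$ by contractible subpolyhedra, closed under nonempty intersection. By the nerve theorem $\Delta\simeq K$, so $\Delta$ is contractible.

The group $G$ acts cocompactly on $\Delta$. The stabilizer of a chain is $\Gamma_A$, where $A$ is the smallest flat of the chain. Call a vertex of $\Delta$ a \emph{point} if it has type $\emptyset$. No two points are adjacent, and the link of each point is the barycentric subdivision of $L$. The group $G$ acts freely on the points. Choose an integer-valued function $f$ on the points with $f(\gamma p)=\phi(\gamma)+f(p)$ for $\gamma\in G$. It is unbounded.

Let $\Delta_r$ be the full subcomplex obtained by deleting the points with $|f|>r$. By Lemma \ref{char}, all cell stabilizers in $H$ are of type $F_n$. By the same lemma, a $G$-orbit of chains that contain no point splits into finitely many $H$-orbits. So $\Delta_r$ is $H$-cocompact, and Theorem \ref{brown} applies.

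We recover $\Delta$ from $\Delta_r$ by attaching a cone on $L$ for each deleted point. Therefore
$$\widetilde H_i(\Delta_r;R)\cong H_{i+1}(\Delta,\Delta_r;R)\cong\bigoplus_{|f(p)|>r}\widetilde H_i(L;R),$$
and the maps of the system are the projections. This system is essentially trivial exactly when $\widetilde H_i(L;R)=0$. This proves (3).

For (2), it now suffices to assume that $L$ is connected, and to show that $H$ is finitely presented exactly when $\pi_1(L)=1$. In this case each $\Delta_r$ is connected, and the maps between the groups $\pi_1(\Delta_r)$ are onto by van Kampen's theorem. If $\pi_1(L)=1$, attaching the cones does not change the fundamental group. So $\pi_1(\Delta_r)=1$, and $H$ is finitely presented.

Suppose that $\pi_1(L)\ne1$. We must show that $\pi_1(\Delta_r)\ne1$ for all $r$. Choose a point $p$ with $|f(p)|>r$, and let $\Delta'\supset\Delta_r$ be the full subcomplex obtained by deleting only $p$. For every vertex $A$ of $\Delta'$, the space $A\setminus\{p\}$ is simply connected, since $b\ge3$. So there is a map from the $2$-skeleton of $\Delta'$ to $K\setminus\{p\}$ that sends a chain with largest flat $A$ into $A\setminus\{p\}$.

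Next map $K\setminus\{p\}$ to $L$ as follows. Take the initial unit vector of the geodesic of $K$ from $p$ to a given point, and use the squared norms of its $m$ blocks as barycentric coordinates. If $A$ is a flat of type $\sigma$ through $p$, this sends $A\setminus\{p\}$ into the simplex $\sigma$. On the $2$-skeleton of the link of $p$, the composite is therefore homotopic, along straight lines, to the inclusion into $L$. So $\pi_1(L)$ injects into $\pi_1(\Delta')$. The link of $p$ lies in $\Delta_r$, and hence $\pi_1(\Delta_r)\ne1$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{A} stops short of the best conceivable statement. That would be $n=d/2-1$ for even $d$, and virtual fibering over the circle for odd $d$. We have not proved either. The loss of $C\sqrt d\log d$ comes from Lemma \ref{goe}: the probability of a deficient Hessian has to outweigh the $e^{Cd\log d}$ possible positions of a leaf. The correction $\Psi$ costs only two further degrees. We have not tried to estimate $C$, and the theorem says nothing in small dimensions.

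In Theorem \ref{B} the group depends on $n$. Once $n$ exceeds $\dim L$, the theorem determines exactly which properties $F_j$ hold for $H$ if $L$ is not contractible, and which properties $FP_j(R)$ hold if $L$ is not acyclic over $R$. It does not produce a single subgroup of type $FP_\infty$ that is not finitely presented. The argument of Section 4 would give one if the kernels in Lemma \ref{char} could be made of type $F_\infty$, in a version of the construction where all flats other than points have odd dimension.

\end{document}
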